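# Optimal Inapproximability of Biclique Partition, Nonnegative Rank and Communication Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Biclique Partition problem asks to split the edges of a graph into as few complete bipartite subgraphs as possible. We prove that for every $\varepsilon>0$ it is NP-hard to approximate within $n^{1-\varepsilon}$ on bipartite graphs with $n$ vertices. This bound was claimed in 2014, but the proof was later found to be incorrect. We derive it from a stronger statement: given an $N\times N$ binary matrix, it is NP-hard to tell whether its deterministic communication complexity is at most $\varepsilon\log N$, or whether covering its ones takes at least $N^{1-\varepsilon}$ rectangles. Consequently, the nonnegative rank and the partition number are NP-hard to approximate within $N^{1-\varepsilon}$, and deterministic communication complexity is NP-hard to approximate within every constant factor. Unless NP has quasi-polynomial time algorithms, the last factor improves to $(\log N)^{\Omega(1)}$.

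## 1 Introduction

Decomposing the edges of a graph into cliques or bicliques is a combinatorial form of matrix factorization. There are two versions of each such problem. In a *cover* the parts may overlap, and in a *partition* they may not. For exact parameterized algorithms, partitions are the easier version, because they can be described by linear algebra. Chandran, Issac and Karrenbauer [5] used this to partition a bipartite graph into $k$ bicliques in time $2^{O(k^2)}n^{O(1)}$, whereas the known algorithms for covers are doubly exponential in $k$. Feldmann, Issac and Rai [7] carried the approach over to weighted clique partitions. In this paper we study the approximability of the problem at the origin of this line of work.

> **Biclique Partition**
>
> **Input:** a graph $G$
>
> **Output:** a partition of the edges of $G$ into the minimum number of bicliques (complete bipartite subgraphs)

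For approximation, it is the covers that are better understood. Chalermsook, Heydrich, Holm and Karrenbauer [4] showed that Biclique Cover is NP-hard to approximate within $n^{1-\varepsilon}$. They stated the same bound for Biclique Partition, but that claim has an acknowledged error, as recorded in [7, Section 1.2]. Biclique Partition is NP-hard [14] and has an $O(n/\log n)$-approximation [5]. To our knowledge, NP-hardness was not known for any super-constant factor. We determine the correct exponent.

**Theorem 1.** *For every $\varepsilon>0$, it is NP-hard to approximate Biclique Partition within $n^{1-\varepsilon}$ on bipartite graphs with $n$ vertices.*

Our reduction proves more, and this is best explained in terms of matrices. Let $M$ be a binary matrix. A *rectangle* is a product of a set of rows and a set of columns. Consider the following measures.

- The *Boolean rank* $\operatorname{cov}(M)$ is the least number of all-ones rectangles that cover the ones of $M$.
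- The *nonnegative rank* $\operatorname{rank}_+(M)$ is the least number of nonnegative rank-one matrices that sum to $M$.
- The *binary rank* $\operatorname{bin}(M)$ is the least number of all-ones rectangles that partition the ones of $M$. This is the optimum of Biclique Partition on the graph with biadjacency matrix $M$.
- The *partition number* $\operatorname{part}(M)$ is the least number of monochromatic rectangles that partition all entries of $M$.
- The *deterministic communication complexity* $\operatorname{cc}(M)$ is the least number of bits that Alice, who holds a row $x$, and Bob, who holds a column $y$, must exchange in the worst case so that both learn $M_{x,y}$ [23].

They satisfy the standard inequalities
$$\operatorname{cov}(M)\le \operatorname{rank}_+(M)\le \operatorname{bin}(M)\le \operatorname{part}(M)\le 2^{\operatorname{cc}(M)}. \tag{1}$$
Our main result is a gap between the two ends of this chain.

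**Theorem 2.** *For every $\varepsilon>0$, given a symmetric matrix $M\in\{0,1\}^{N\times N}$, it is NP-hard to distinguish between the cases*

- **YES:** $\operatorname{cc}(M)\le\varepsilon\log N$, *and*
- **NO:** $\operatorname{cov}(M)\ge N^{1-\varepsilon}$.

*This holds even if the real rank of $M$ is promised to be at most $N^{\varepsilon}$.*

By (1), every measure in the chain is at most $N^{\varepsilon}$ in the first case and at least $N^{1-\varepsilon}$ in the second. Applying this with $\varepsilon/3$ gives Theorem 1, and we also obtain the following.

**Corollary 3.** *For every $\varepsilon>0$, the nonnegative rank, the binary rank and the partition number of an $N\times N$ binary matrix are NP-hard to approximate within $N^{1-\varepsilon}$. Deterministic communication complexity is NP-hard to approximate within every constant factor, and within an additive error of $(1/2-\varepsilon)\log N$.*

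Theorem 2 also shows that, unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm can find a partition into $k^{O(1)}$ bicliques whenever one into $k$ bicliques exists.

Communication complexity is always at most $\lceil\log N\rceil+1$. Under a stronger assumption we rule out approximation factors that are a fixed power of this trivial bound.

**Theorem 4.** *There is a constant $c>0$ such that no polynomial-time algorithm approximates $\operatorname{cc}(M)$ within $(\log N)^{c}$ on $N\times N$ binary matrices, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{(\log n)^{O(1)}})$.*

All our reductions are deterministic.

### 1.1 Our techniques

Reductions for covering problems usually start from graph colouring and dispose of the irrelevant entries with a few overlapping rectangles. A partition does not allow this. There is also a more basic obstacle. The real rank is a lower bound on the binary rank, and it can be computed efficiently. A hard instance must therefore have small real rank, and so a reduction has to produce a separation between rank and binary rank on NO instances, which disappears on YES instances.

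We start from a graph $G=(V,E)$ with $s$ vertices that either has small chromatic number or has small independence number. Alice and Bob hold tuples $x,y\in V^t$. A *term* prescribes some coordinates in which $x_i$ and $y_i$ are adjacent, and some in which they are equal. We fix a family of terms, each involving at most $d$ coordinates, such that any two terms make opposite demands on some coordinate. The entry $M_{x,y}$ is zero exactly if $(x,y)$ meets the demands of a term.

Suppose that $G$ has a proper colouring with few colours. Comparing the colours of $x_i$ and $y_i$ is cheap, and it always excludes one of the two relations: vertices of the same colour are not adjacent, and vertices of different colours are not equal. After all colours are compared, at most one term remains possible. The players check it directly, with about $d\log s$ bits.

Suppose instead that $G$ has no large independent set. We show that then every set of tuples of density more than $s^{-r/2}$ contains a pair that meets the demands of a term, where $r$ is roughly $d^{3/2}$. Thus $s^{r/2}$ rectangles are needed just to cover the diagonal of $M$. Since $r/d$ can be made arbitrarily large, a disperser turns this gap into that of Theorem 2.

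The second case is the main difficulty. The usual lifting theorems need a specific gadget, such as inner product or indexing, while all we know about $G$ is its independence number. Moreover, a dense set of tuples may satisfy parity checks, so that equality in some coordinates forces equality in another. Our terms are arranged so that these dependencies can be counted in a fixed order. Once an *address* is chosen, each coordinate outside one small cell is either never required to be adjacent or never required to be equal. A pruning argument then finds a term that is free of dependencies.

Several ingredients come from earlier work. Graphs defined by equality patterns of tuples were used by Razborov [19] and by Huang and Sudakov [13] to separate chromatic number from rank and from biclique partition number. Göös [10] obtained superpolynomial separations from unambiguous DNFs. Our family of terms is an explicit variant, with weaker parameters, of the DNF of Balodis, Ben-David, Göös, Jain and Kothari [3], which in turn uses the cheat sheets of Aaronson, Ben-David and Kothari [1]. The pruning step is close to arguments of Füredi [8], Raz and McKenzie [18] and Zhu [24]. The final amplification follows Zuckerman [25]. What is new here is the use of a colouring to identify the only possible term, together with a rectangle bound that works for an arbitrary graph of small independence number.

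### 1.2 Related results

Jiang and Ravikumar [14] proved that binary rank is NP-hard, in their study of unambiguous automata. Babu and Jacob [2] recently showed that Biclique Partition remains NP-hard on split graphs. For Biclique Cover, the result of [4] improved an $n^{1/3-\varepsilon}$ bound of Gruber and Holzer [11]. Parnas [17] surveys the Boolean and binary rank.

Nonnegative rank governs the size of linear programming formulations, as shown by Yannakakis [22]. Computing it exactly is NP-hard [20, 21]. We are not aware of an earlier proof of NP-hardness for a super-constant approximation factor.

Yao [23] asked in 1979 whether computing communication complexity is NP-complete. Kushilevitz and Weinreb [16] proved hardness of approximation under cryptographic assumptions. NP-hardness of the exact problem was established only in 2025, by Hirahara, Ilango and Loff [12] and by Gaspers, He and Mackenzie [9]. To our knowledge, Corollary 3 is the first NP-hardness result for approximating it within a constant factor larger than one.

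### 1.3 Preliminaries

Logarithms are to base 2, and $[t]=\{1,\dots,t\}$. Graphs have no loops. We write $\chi(G)$ and $\alpha(G)$ for the chromatic number and the independence number of $G$.

Let $M$ be a square binary matrix whose rows and columns are indexed by the same set. We call a set $S$ of indices **solid** if $M_{x,y}=1$ for all $x,y\in S$. The diagonal entries of an all-ones rectangle $X\times Y$ are indexed by the solid set $X\cap Y$. This gives the following.

**Fact 5.** *If an $N\times N$ binary matrix $M$ has only ones on its diagonal, and every solid set has size at most $m$, then $\operatorname{cov}(M)\ge N/m$.*

We use three results from the literature. The first two are the gap forms of the hardness of colouring, due to Feige and Kilian [6] and to Khot [15] respectively. Both were derandomized by Zuckerman [25].

**Fact 6** ([6, 25])**.** *For every $\eta>0$, given a graph $G$ with $s$ vertices, it is NP-hard to distinguish $\chi(G)\le s^{\eta}$ from $\alpha(G)\le s^{\eta}$.*

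**Fact 7** ([15, 25])**.** *There is a $\gamma\in(0,1)$ with the following property. Given a graph $G$ with $s$ vertices, and putting $g=2^{(\log s)^{1-\gamma}}$, it is NP-hard under quasi-polynomial time reductions to distinguish $\chi(G)\le g$ from $\chi(G)\ge s/g$.*

The third is Zuckerman's disperser theorem. For sources of $\nu$ bits and constant entropy rate, it gives dispersers of degree $O(\nu/\log(1/\sigma))$ that reach a $\sigma$-fraction of the outputs. We state it for $\sigma=2^{-\theta\nu}$.

**Fact 8** ([25])**.** *For every $\varepsilon>0$ there are constants $a\ge1$ and $\beta\in(0,1]$ with the following property. For every fixed $\theta\in(0,1)$ and all large $\nu$, there is a polynomial-time computable function*
$$\mathrm{Dis}\colon\{0,1\}^{\nu}\times[L]\to\{0,1\}^{m},\qquad m\ge\beta\nu,\quad L\le a/\theta,$$
*such that $|\mathrm{Dis}(X\times[L])|\ge 2^{m-\theta\nu}$ for every $X\subseteq\{0,1\}^\nu$ with $|X|\ge2^{\varepsilon\nu}$.*

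## 2 An unambiguous family of terms

A **term** is a pair $(P,Z)$ of disjoint sets of variables. We call the variables in $P$ *positive* and those in $Z$ *negative*. The *width* of the term is $|P|+|Z|$. A binary assignment *satisfies* the term if it is $1$ on $P$ and $0$ on $Z$. Two terms **conflict** if some variable is positive in one and negative in the other. No assignment satisfies two conflicting terms.

Let $q$ be a sufficiently large prime, and put
$$r=\lfloor (q-1)\sqrt q\rfloor,\qquad \ell=\lceil\log r\rceil,\qquad d=7q\ell .$$

We first describe a **board**. It has one variable for each of the $q^2$ points of the plane $\mathbb F_q^2$, and one variable for each of the $q^2$ non-vertical lines. There are two types of *board terms*.

- **Type 1.** For each non-vertical line $e$, there is a term in which $e$ is positive and the $q$ points on $e$ are negative.
- **Type 0.** Let $H$ be a set of points that lies in the union of two vertical lines and is disjoint from at most $q$ non-vertical lines. For each such $H$, there is a term in which the points of $H$ are positive and the non-vertical lines disjoint from $H$ are negative.

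Every board term has a positive variable and width at most $3q$. The number of board terms is at most $q^2+\binom q2 4^{q}\le 2^{4q}$.

**Lemma 9.** *Any two board terms of different types conflict. Moreover, for every set $F$ of fewer than $r$ variables, there is a board term of each type that has no positive variable in $F$.*

*Proof.* Consider the terms given by a line $e$ and a set $H$. If $e$ contains a point of $H$, they conflict on that point. Otherwise they conflict on $e$.

Since $|F|<r\le q^2$, some non-vertical line is not in $F$, and it gives the required term of type 1.

For type 0, take the two vertical lines that contain the fewest points of $F$. Each contains at most $|F|/(q-1)\le\sqrt q$ such points. Let $H$ be the union of these two lines minus $F$. A non-vertical line is disjoint from $H$ only if it meets both vertical lines in points of $F$. Two points determine a line, so there are at most $\sqrt q\cdot\sqrt q=q$ such lines. Hence $H$ gives a term of type 0. ∎

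Board terms of the same type need not conflict. We repair this with a cheat sheet. Take $\ell$ disjoint boards, and let $B$ be the set of all their variables. For each **address** $b\in\{0,1\}^{\ell}$, add a **cell** $C_b$ of $4q\ell$ new variables. We identify the set of all variables with $[t]$, where
$$t=2q^2\ell+4q\ell\,2^{\ell}.$$
For large $q$ we have
$$d\le t\le q^3,\qquad r<t,\qquad \frac rd\ge\frac{\sqrt q}{28\log q}. \tag{2}$$

Fix an injective encoding of the $\ell$-tuples of board terms by strings of $4q\ell$ bits. For each such tuple $(\tau_1,\dots,\tau_\ell)$ we define one term on $[t]$, as follows. Let $b_j$ be the type of $\tau_j$, so that the types form an address $b$. On the $j$-th board, the term agrees with $\tau_j$. On the cell $C_b$, it spells out the encoding of the tuple, with positive variables for ones and negative variables for zeros. It uses no other cell. Let $\Phi$ be the family of all these terms.

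For an address $b$, let $Y_b\subseteq B$ consist of the line variables of the boards $j$ with $b_j=1$ and the point variables of the boards $j$ with $b_j=0$.

**Lemma 10.** *The family $\Phi$ has the following properties.*

1. *Every term has a positive variable and width at most $d$.*
2. *Any two distinct terms conflict.*
3. *For every address $b$ and every $F\subseteq Y_b$ with $|F|<r$, there is a term $(P,Z)\in\Phi$ with*
$$P\subseteq (Y_b\setminus F)\cup C_b\qquad\text{and}\qquad Z\subseteq (B\setminus Y_b)\cup C_b .$$

*Proof.* The first property holds because each board term has a positive variable, and the width is at most $3q\ell+4q\ell=d$.

Consider two distinct terms. If their addresses differ in position $j$, they conflict on the $j$-th board by Lemma 9. If their addresses agree, they spell out different strings on the same cell. This proves the second property.

For the third, use Lemma 9 to choose on each board $j$ a term of type $b_j$ with no positive variable in $F$. By the definition of $Y_b$, its positive variables lie in $Y_b$ and its negative variables lie outside $Y_b$. The resulting tuple has address $b$ and gives the required term. ∎

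## 3 The reduction

Let $G=(V,E)$ be a graph with $s$ vertices. A pair of tuples $x,y\in V^t$ **realizes** a term $(P,Z)$ if
$$x_iy_i\in E\ \text{ for all } i\in P,\qquad\text{and}\qquad x_i=y_i\ \text{ for all } i\in Z .$$
We define the matrix $M(G)$, with rows and columns indexed by $V^t$, by
$$M(G)_{x,y}=\begin{cases}0&\text{if $(x,y)$ realizes some term of $\Phi$,}\\ 1&\text{otherwise.}\end{cases}$$
This matrix is symmetric. It has only ones on its diagonal, since every term has a positive variable and $G$ has no loops. Since the terms conflict pairwise, we have $|\Phi|\le2^t$, and so $M(G)$ can be computed in time polynomial in $s^t$.

### 3.1 Upper bounds

**Lemma 11.** *Suppose that $\log s\ge 4t$. Then:*

1. *the real rank of $M(G)$ is at most $s^{2d}$, and*
2. *if $\chi(G)\le s^{1/t}$, then $\operatorname{cc}(M(G))\le 2d\log s$.*

*Proof.* Two vertices cannot be both equal and adjacent, so each pair $(x,y)$ realizes at most one term. Thus $M(G)$ is the all-ones matrix minus the sum, over all terms, of the indicator matrix of the pairs realizing that term. Each indicator matrix has at most $s^d$ distinct rows. The rank is therefore at most $1+2^ts^d\le s^{2d}$.

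For the second statement, fix a proper colouring of $G$ with $\chi(G)$ colours. The players use the following protocol.

1. Alice sends the colours of $x_1,\dots,x_t$.
2. Bob sends the string $\rho\in\{0,1\}^t$ in which $\rho_i=1$ exactly if $x_i$ and $y_i$ have different colours.
3. If $\rho$ satisfies no term of $\Phi$, the output is $1$.
4. Otherwise, $\rho$ satisfies a unique term $(P,Z)$, by Lemma 10(2). Alice sends $x_i$ for all $i\in P\cup Z$. Bob announces $0$ if $(x,y)$ realizes this term, and $1$ if not.

Adjacent vertices have different colours, and equal vertices have the same colour. Hence any term realized by $(x,y)$ is satisfied by $\rho$, and the protocol is correct. The number of bits sent is at most
$$t\lceil\log\chi(G)\rceil+t+d\lceil\log s\rceil+1\le (d+1)\log s+2t+d+1\le 2d\log s. \qquad ∎$$

### 3.2 Solid sets are small

We now bound the solid sets of $M(G)$ in terms of $\alpha(G)$ alone.

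Let $i\in R\subseteq[t]$. Two tuples $x,y\in V^t$ are **$(i,R)$-neighbours** if $x_iy_i\in E$ and $x_j=y_j$ for all $j\in R\setminus\{i\}$. Nothing is required outside $R$. A set of tuples is **$(i,R)$-thin** if it contains no pair of $(i,R)$-neighbours. Note that every subset of an $(i,R)$-thin set is $(i,R)$-thin.

We first show that a set which is thin in many coordinates, in a suitable order, must be small.

**Claim 12.** *Let $i_1,\dots,i_r\in[t]$ be distinct. Suppose that for every $h\in[r]$ the set $S\subseteq V^t$ is $(i_h,R_h)$-thin, where $R_h$ contains none of $i_{h+1},\dots,i_r$. Then $|S|\le\alpha(G)^r s^{t-r}$.*

*Proof.* We count the tuples in $S$ by first choosing the $t-r$ coordinates outside $\{i_1,\dots,i_r\}$, and then the coordinates $i_1,\dots,i_r$ in this order. When we reach $i_h$, all coordinates in $R_h\setminus\{i_h\}$ have been chosen. By thinness, the values of coordinate $i_h$ that can still be completed to a tuple in $S$ form an independent set of $G$. So there are at most $\alpha(G)$ choices. ∎

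Next we show that a set either contains all patterns on given coordinates or has a large thin subset.

**Claim 13.** *Let $S\subseteq V^t$ be nonempty, and let $Y\subseteq R\subseteq[t]$. At least one of the following holds.*

- *(a) For every $P\subseteq Y$, some pair of tuples in $S$ realizes the term $(P,R\setminus P)$.*
- *(b) For some $i\in Y$, the set $S$ has an $(i,R)$-thin subset of size at least $|S|/t$.*

*Proof.* We delete tuples from $S$ one at a time. As long as there are a remaining tuple $x$ and an index $i\in Y$ such that $x$ has no remaining $(i,R)$-neighbour, we delete $x$ and give it the label $i$.

Suppose that all tuples get deleted. Then some label $i$ is given to at least $|S|/t$ tuples. No two of these are $(i,R)$-neighbours, because the one deleted later was still present when the other was deleted. So (b) holds.

Otherwise a nonempty set $S'$ remains, in which every tuple has an $(i,R)$-neighbour for every $i\in Y$. Let $P=\{p_1,\dots,p_k\}\subseteq Y$. Pick any $x^0\in S'$, and for $h=1,\dots,k$ let $x^h\in S'$ be a $(p_h,R)$-neighbour of $x^{h-1}$. Along this sequence, the coordinates in $R\setminus P$ never change. Each coordinate in $P$ changes exactly once, to an adjacent vertex. Hence $(x^0,x^k)$ realizes $(P,R\setminus P)$, and (a) holds. ∎

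**Lemma 14.** *Every solid set $S$ of $M(G)$ satisfies $|S|\le t^{r^2}\alpha(G)^r s^{t-r}$.*

*Proof.* We may assume that $S$ is nonempty. We maintain a nonempty subset $S'\subseteq S$, starting with $S'=S$. Since $2^\ell\ge r$, we can fix $r$ distinct addresses, which we process one after another.

To process an address $b$, set $F=\emptyset$ and repeat the following step. Throughout, $F\subseteq Y_b$, and $|F|<r$ at the start of each step. Apply Claim 13 to $S'$ with
$$R=(B\setminus F)\cup C_b,\qquad Y=(Y_b\setminus F)\cup C_b .$$
By Lemma 10(3), there is a term $(P,Z)\in\Phi$ with $P\subseteq Y$ and $Z\subseteq R\setminus P$. In outcome (a), a pair in $S'$ would realize this term, which is impossible because $S$ is solid. Hence outcome (b) holds for some $i\in Y$. We replace $S'$ by an $(i,R)$-thin subset of size at least $|S'|/t$, and continue as follows.

- If $i\in C_b$, we record the pair $(i,R)$ and move on to the next address.
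- If $i\in Y_b\setminus F$, we add $i$ to $F$. If now $|F|=r$, we stop the whole process.

Each address takes at most $r$ steps, so the final set satisfies $|S'|\ge|S|/t^{r^2}$. It is $(i,R)$-thin for every pair $(i,R)$ found along the way. It remains to show that Claim 12 applies to $S'$. There are two cases.

Suppose first that the process stopped with $|F|=r$, and let $f_1,\dots,f_r$ be the elements of $F$ in the order in which they were added. Then $S'$ is $(f_h,R_h)$-thin for a set $R_h$ that contains none of $f_1,\dots,f_{h-1}$. So Claim 12 applies to the sequence $f_r,\dots,f_1$.

Otherwise, a pair $(i,R)$ with $i\in C_b$ and $R\subseteq B\cup C_b$ was recorded for each of the $r$ addresses $b$. The cells are disjoint from each other and from $B$. Hence the recorded indices are distinct, and each set $R$ avoids the indices recorded for the other addresses. So Claim 12 applies to them in any order.

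In both cases $|S'|\le\alpha(G)^rs^{t-r}$, and the lemma follows. ∎

## 4 Hardness of approximation

### 4.1 Optimal hardness for the rank measures

The matrix $M(G)$ has $s^t$ rows, which is much more than the lower bound on $\operatorname{cov}(M(G))$ given by Lemma 14. To close this difference, we take an entrywise product of several copies of $M(G)$, indexed through a disperser.

*Proof of Theorem 2.* Fix $\varepsilon\in(0,1)$, and let $a$ and $\beta$ be the constants of Fact 8. By (2), we can fix a prime $q$ with $r/d\ge8a/\varepsilon$. Now $r$, $d$, $t$ and $\Phi$ depend only on $\varepsilon$.

We reduce from the problem of Fact 6 with $\eta=1/t$. Let $G=(V,E)$ be the input graph and $s=|V|$. We may assume that $s$ exceeds any given constant, since smaller instances can be solved directly. Put
$$\nu=\Big\lceil\frac{t\log s}{\beta}\Big\rceil,\qquad N=2^{\nu},\qquad \theta=\frac{\beta r}{4t}.$$
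Let $\mathrm{Dis}$ be the function given by Fact 8 for these parameters. Then
$$L\le\frac{4at}{\beta r},\qquad 2^m\ge s^t,\qquad 2^{-\theta\nu}\ge\tfrac12\,s^{-r/4}. \tag{3}$$

Let $\pi\colon\{0,1\}^m\to V^t$ be reduction modulo $s^t$, where both sets are identified with intervals of integers. Every tuple has at most $2\cdot 2^m/s^t$ preimages under $\pi$. For $j\in[L]$, put $\varphi_j(u)=\pi(\mathrm{Dis}(u,j))$. The reduction outputs the matrix
$$M^*_{u,v}=\prod_{j=1}^{L}M(G)_{\varphi_j(u),\,\varphi_j(v)},\qquad u,v\in\{0,1\}^{\nu}.$$
It is a symmetric binary $N\times N$ matrix with only ones on its diagonal. As $N=s^{O(1)}$, it can be computed in polynomial time. By (3) and the choice of $q$,
$$2dL\log s\le\frac{8ad}{r}\cdot\frac{t\log s}{\beta}\le\varepsilon\log N. \tag{4}$$

The rank of an entrywise product is at most the product of the ranks. So Lemma 11(1) and (4) show that $M^*$ has rank at most $s^{2dL}\le N^{\varepsilon}$.

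Suppose that $\chi(G)\le s^{1/t}$. The players evaluate the $L$ factors of $M^*_{u,v}$ one after another, using Lemma 11(2). By (4), this gives $\operatorname{cc}(M^*)\le\varepsilon\log N$.

Now suppose that $\alpha(G)\le s^{1/t}$, so that in particular $\alpha(G)\le s^{1/4}$. For large $s$ we have $t^{r^2}\le s^{r/4}$. By Lemma 14, every solid set of $M(G)$ then has size at most $s^{t-r/2}$.

Let $X$ be a solid set of $M^*$. Each set $\varphi_j(X)$ is solid in $M(G)$, and so
$$|\mathrm{Dis}(X\times[L])|\le L\cdot s^{t-r/2}\cdot\frac{2\cdot2^m}{s^t}=2L\,s^{-r/2}\,2^m<2^{m-\theta\nu}.$$
The last inequality holds for large $s$ by (3), because $L$ is bounded by a constant. Fact 8 now implies $|X|<N^{\varepsilon}$. By Fact 5, we conclude that $\operatorname{cov}(M^*)\ge N^{1-\varepsilon}$. ∎

### 4.2 A larger factor for communication complexity

For Theorem 4 no disperser is needed. Instead we let $q$ grow with the input.

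*Proof of Theorem 4.* We reduce from the problem of Fact 7. Let $G$ be the input graph, with a large number $s$ of vertices, and let $\gamma$ and $g$ be as in that fact. Choose a prime $q$ with
$$\tfrac12(\log s)^{\gamma/4}\le q\le(\log s)^{\gamma/4},$$
and output $M(G)$. By (2), we have $t\le(\log s)^{3\gamma/4}$. The matrix therefore has $N=s^t\le 2^{(\log s)^2}$ rows, and it can be computed in quasi-polynomial time.

Suppose that $\chi(G)\le g$. Since $g\le s^{1/t}$ and $\log s\ge4t$, Lemma 11(2) gives
$$\operatorname{cc}(M(G))\le2d\log s.$$

Now suppose that $\chi(G)\ge s/g$. Remove independent sets of size more than $2g$ from $G$ for as long as possible, and let $G'$ be the remaining graph. Then $\alpha(G')\le2g$. Fewer than $s/(2g)$ sets were removed, so $\chi(G')\ge s/(2g)$. In particular, $G'$ has $s'\ge s/(2g)$ vertices.

The matrix $M(G')$ is a submatrix of $M(G)$. Applying Lemma 14 and Fact 5 to it, and using (1), we get
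$$2^{\operatorname{cc}(M(G))}\ge\operatorname{cov}(M(G'))\ge\Big(\frac{s'}{t^{r}\alpha(G')}\Big)^{r}\ge\Big(\frac{s}{4g^2t^{r}}\Big)^{r}\ge s^{r/2}.$$
Here the last step uses $\log g=o(\log s)$ and $r\log t\le3q^{3/2}\log q=o(\log s)$.

By (2), the ratio between the two cases is at least
$$\frac{r}{4d}\ge\frac{\sqrt q}{112\log q}\ge(\log s)^{\gamma/9}\ge(\log N)^{\gamma/18}$$
for large $s$. An approximation within $(\log N)^{\gamma/20}$ would thus distinguish them in quasi-polynomial time. This proves the theorem with $c=\gamma/20$. ∎

## 5 Conclusion and Open Problems

We proved that for every measure between the Boolean rank and the exponential of the deterministic communication complexity, it is NP-hard to distinguish the values $N^{\varepsilon}$ and $N^{1-\varepsilon}$. This settles the polynomial-time approximability of Biclique Partition and of nonnegative rank, up to $\varepsilon$ in the exponent. The following questions remain.

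- What is the largest exponent $c$ for which Theorem 4 holds? Does some $c>0$ already follow from $\mathrm P\ne\mathrm{NP}$?
- A partition into $k$ bicliques can be found in time $2^{O(k^2)}n^{O(1)}$ if it exists [5]. How much time can be saved if $k^{O(1)}$ bicliques are allowed in the output?
- Does the gap of Theorem 2 hold for the Weighted Edge Clique Partition problem of [7]? That is, is it NP-hard to distinguish instances with $n$ vertices that need at most $n^{\varepsilon}$ cliques from those that need at least $n^{1-\varepsilon}$?
- Is positive semidefinite rank NP-hard to approximate within $N^{1-\varepsilon}$? Our instances cannot show this, since the positive semidefinite rank of a binary matrix is at most its real rank.
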